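\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\vj}{\mathbf{j}}
\newcommand{\vk}{\mathbf{k}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Kl}{\mathrm{Kl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Roots of quadratic congruences]{Roots of Quadratic Congruences beyond the Square-Root Level}
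\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11L07, 11L05}
\keywords{Binary quadratic forms, Weyl sums, Kloosterman fractions, Burgess method.}

\begin{abstract}
We study the Weyl linear form for the roots of a quadratic congruence, taken over the moduli of size $x$ that are divisible by $N$. The estimates of Duke, Friedlander and Iwaniec, of T\'oth and of Ngo save a power of $x$ when $N\leq x^{1/2-\eta}$. We save a power for every $N\leq x^{2/3-\eta}$, for either sign of the discriminant and all frequencies of polynomial size. In the whole range $N\leq x^{1-\eta}$ we save a power on average over $N$, and also for each $N$ without large prime factors. Below the square root we raise Ngo's saving exponent from $\frac1{13}$ to $\frac14$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a polynomial $f(X)=\alpha X^2+\beta X+\gamma\in\bZ[X]$ whose discriminant $\Delta=\beta^2-4\alpha\gamma$ is not a square. For an integer $h$ put
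$$
\rho_h(n)=\sum_{\substack{\nu \bmod n\\ n\mid f(\nu)}}e\Big(\frac{h\nu}{n}\Big),
\qquad
\cW_h(x,N)=\sum_{\substack{x<n<2x\\ N\mid n}}\rho_h(n).
$$
The number of roots $\varrho(n)=\rho_0(n)$ is $O(n^\epsilon)$, so the Weyl linear form $\cW_h(x,N)$ is trivially $O(x^{1+\epsilon}/N)$. Sieve methods ask for a better bound when $h\neq0$, for levels $N$ that are as large as possible.

For $N=1$ and fixed $h\ne 0$, Hooley \cite{Hooley1} obtained the bound $x^{3/4+\epsilon}$, which Bykovskii \cite{By} and Hejhal \cite{Hejhal} lowered to $x^{2/3+\epsilon}$. Large levels were treated by Duke, Friedlander and Iwaniec \cite{DFI} for $\Delta<0$ and by T\'oth \cite{Toth} for $\Delta>0$, on the way to the equidistribution of the roots to prime moduli. The former gain a factor $(N^2/x)^{1/20}$ over the trivial bound. Ngo \cite[Theorem 1.1]{Ngo} sharpened T\'oth's estimate to
\begin{equation}\label{eq:Ngo}
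\cW_h(x,N)\ll\Big(\frac xN\Big(\frac{|h|N^2}{x}\Big)^{\frac1{13}}+|h|\Big)x^\epsilon\qquad(\Delta>0).
\end{equation}
Strong estimates for smoothed and averaged versions of $\cW_h(x,N)$ are due to de la Bret\`eche and Drappeau \cite{BD} and to Grimmelt and Merikoski \cite{GM}. To our knowledge, no power saving was known for a given frequency and a general individual level $N\geq x^{1/2}$.

Our main result passes this barrier. We write $n_{>y}$ for the largest divisor of $n$ whose prime factors all exceed $y$. In the theorems below $\Delta$ may have either sign and $x\geq3$. Implied constants may depend on $f$, $\eta$, $k$ and $\epsilon$.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $\delta=\delta(\eta)>0$ such that
\begin{equation}\label{eq:main}
\cW_h(x,N)\ll \frac{x^{1-\delta}}{N}
\end{equation}
whenever $1\leq|h|\leq x^{1/\eta}$ and $N\leq x^{\frac23-\eta}$. More generally, \eqref{eq:main} holds for these $h$ as soon as
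\begin{equation}\label{eq:hypothesis}
\frac xN\geq x^{\eta}\,y^2\Big(\frac{N}{\gcd(h,N)}\Big)_{>y}^{1/2}\qquad\text{for some }y\geq1.
\end{equation}
\end{theorem}

The first assertion follows from the second with $y=1$. The second also covers every $N\leq x^{1-3\eta}$ with no prime factor above $(x/N)^{1/3}$. Next we give explicit exponents.

\begin{theorem}\label{thm:explicit}
{\rm(1)} For all $N$ and $1\leq|h|\leq x/N$ one has
\begin{equation}\label{eq:quarter}
\cW_h(x,N)\ll x^{\frac34+\epsilon}N^{-\frac12}=\frac{x^{1+\epsilon}}{N}\Big(\frac{N^2}{x}\Big)^{\frac14}.
\end{equation}

{\rm(2)} Let $k\geq2$ be an integer. If $N$ is squarefree, $x\leq N^{2+\frac1{2k}}$ and $1\leq|h|\leq N$, then
\begin{equation}\label{eq:Burgess}
\cW_h(x,N)\ll\Big(\frac xN\Big)^{1-\frac1{2k}}N^{\frac{k+1}{4k^2}}\gcd(h,N)^{\frac1{4k}}x^\epsilon.
\end{equation}
\end{theorem}

Our last theorem concerns the whole range of levels.

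\begin{theorem}\label{thm:whole}
Let $\eta>0$ and $1\leq|h|\leq x^{1/\eta}$.

{\rm(1)} There is $\delta=\delta(\eta)>0$ such that
$$
\sum_{N\leq x^{1-\eta}}|\cW_h(x,N)|\ll x^{1-\delta}.
$$

{\rm(2)} For every $N\leq x^{1-\eta}$ one has
$$
\cW_h(x,N)\ll\varrho(N)\,\frac xN\,\frac{\log\log x}{\log x}.
$$
\end{theorem}

\begin{remark}
The bound \eqref{eq:Ngo} is trivial unless $|h|N^2<x$, so \eqref{eq:quarter} supersedes it. For bounded $N$ the exponent of Bykovskii and Hejhal is still better than ours. At a squarefree level $N=x^{1/2}$, the case $k=2$ of \eqref{eq:Burgess} gives $x^{15/32+\epsilon}$ for fixed $h$, against the trivial $x^{1/2+\epsilon}$.

One expects \eqref{eq:main} for every $N\leq x^{1-\eta}$, and we do not prove this. For a prime $N>x^{2/3}$ and fixed $h$, our only individual estimate is the logarithmic saving in Theorem \ref{thm:whole}. The bound \eqref{eq:Burgess} has the saving of Burgess's inequality \cite{Burgess} for modulus $N$ and length $(x/N)^{1/2}$, and the level $x^{2/3}$ corresponds to his length $N^{1/4}$.
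\end{remark}

The proofs use no automorphic forms. The roots correspond to points of a lattice of index about $N$ in $\bZ^2$. We cut the plane into Farey cones of this lattice, a device familiar from lattice point problems (see \cite{IM}). Hooley's passage from roots to Kloosterman fractions \cite{Hooley1} turns the sum over one cone into a very short sum, which depends on a residue class attached to the cone. Because the lattice is stable under a square root of $\Delta$, these classes seldom coincide; the count behind this is related to the kernel estimates at Heegner points in \cite{GM}. We can then follow Burgess in taking a high moment over all classes and applying Weil's bound. Small primes and high prime powers in $N$ are removed by the $q$-analogue of van der Corput's method \cite{HB,GR}. Cubes of large primes lead to a problem about tangencies of curves, which we treat by the polynomial method of Ellenberg, Solymosi and Zahl \cite{ESZ}.

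Section \ref{sec:prelim} contains the tools on exponential sums. Sections \ref{sub:forms}--\ref{sub:spacing} set up the lattice and its cones. The three theorems are proved in Sections \ref{sub:main}--\ref{sub:whole}, apart from two moment estimates which are left to Section \ref{sub:aux}.

\section{Preliminaries}\label{sec:prelim}

The letter $p$ denotes a prime, $\tau$ is the divisor function, and a bar over an integer denotes its inverse to the relevant modulus. The value of $\epsilon>0$ may change from line to line, and $x$ is assumed to be large. The degree of a rational function is the larger of the degrees of its numerator and denominator.

\subsection{Standard estimates}

Kloosterman sums satisfy \cite[Corollary 11.12]{IK}
\begin{equation}\label{eq:Kloosterman}
|\Kl(m,n;c)|\leq\tau(c)\gcd(m,n,c)^{\frac12}c^{\frac12},\qquad
\Kl(m,n;c)=\sum_{\substack{z\bmod c\\ \gcd(z,c)=1}}e\Big(\frac{m\bar z+nz}{c}\Big).
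\end{equation}
If $\Phi\in\bF_p(X)$ has degree at most $D$ and has a simple pole somewhere on the projective line, then Weil's bound (see \cite{Bombieri}) states that
\begin{equation}\label{eq:Weil}
\sum_{\xi\in\bF_p,\ \Phi(\xi)\neq\infty}e\big(\Phi(\xi)/p\big)\ll_D p^{\frac12}.
\end{equation}

Let $u:\bZ\to\mathbb C$ be supported in $[1,L]$ with $|u|\leq1$, and put $\partial_lu(s)=u(s+l)\overline{u(s)}$. Let $H,r_1,\dots,r_m$ be positive integers with $r_iH\leq L$. Applying van der Corput's inequality $m$ times, with shifts that are multiples of $r_1,\dots,r_m$, gives
\begin{equation}\label{eq:vdC}
\Big|\frac1L\sum_su(s)\Big|^{2^m}\ll_m\frac1H+\frac1{H^m}\sum_{1\leq k_1,\dots,k_m\leq H}\Big|\frac1L\sum_s\partial_{k_1r_1}\cdots\partial_{k_mr_m}u(s)\Big|.
\end{equation}

Finally, consider a plane lattice of covolume $V$ and a convex set of area $A$ which is symmetric about the origin. If the set contains two independent lattice points, then it contains $O(A/V)$ lattice points. In any case it therefore contains $O(1+A/V)$ primitive vectors of the lattice.

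\subsection{Tangencies of rational functions}

The next lemma adapts the argument of \cite{ESZ}, in which a plane curve is lifted to three dimensions by recording its slope.

\begin{lemma}\label{lem:jets}
Let $\cG\subset\bF_p(X)$ be a set of functions of degree at most $D$, where $D\geq1$, and let $E\subset\bF_p^3$. The number of pairs $(\xi,G)\in\bF_p\times\cG$ with $G$ regular at $\xi$ and $(\xi,G(\xi),G'(\xi))\in E$ is $O_D(|\cG||E|^{1/3}+p^5)$.
\end{lemma}

\begin{proof}
Let $n=\lfloor|E|^{1/3}\rfloor$. We may assume that $n\geq1$ and, in view of the trivial bound $p|\cG|$, that $p>5Dn$. Since $(n+1)^3>|E|$, some nonzero polynomial $P(X,Y,Z)$ of degree at most $n$ in each variable vanishes on $E$. Let $P_i$ be its $i$th derivative in $Z$. Each rational function $P_i(X,G,G')$ has degree at most $4Dn$. A function $G$ with $P(X,G,G')\neq0$ thus belongs to at most $4Dn$ pairs. It remains to show that only $O(p^4)$ functions $G\in\cG$ satisfy $P(X,G,G')=0$.

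If $P(X,G,Z)$ vanishes identically in $Z$, then $G$ is a root of a fixed nonzero polynomial of degree at most $n$ over $\bF_p(X)$. This accounts for at most $n$ solutions. For any other solution, as $n<p$, there is $0\leq i<n$ with $P_i(X,G,G')=0$ and $P_{i+1}(X,G,G')\neq0$. Since $p>5Dn$, we can choose $\xi\in\bF_p$ at which $G$ is regular and the latter function does not vanish.

We claim that $(i,\xi,G(\xi),G'(\xi))$ determines $G$. Suppose that a solution $G_1\neq G$ gives the same quadruple. Then $G_1-G$ vanishes at $\xi$ to some order $l$ with $2\leq l\leq2D<p$, and $G_1'-G'$ vanishes to order exactly $l-1$. By Taylor's formula,
$$
P_i(X,G_1,G_1')-P_i(X,G,G')\equiv(G_1'-G')P_{i+1}(X,G,G')\pmod{(X-\xi)^l}.
$$
The left side is zero and the right side has order $l-1$. This contradiction proves the claim.
\end{proof}

\subsection{Large values of short sums}

The following result replaces the usual moment bound when the modulus is allowed to contain cubes.

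\begin{proposition}\label{prop:large-values}
Let $D$ and $H$ be positive integers, with $H$ large in terms of $D$. Let $Q\leq H^D$ be a positive integer such that
\begin{equation}\label{eq:lacunary}
p>H\quad\text{and}\quad Q/Q_{>p}<p^4\qquad\text{for every }p\mid Q.
\end{equation}
Let $\Psi(X)=\sum_iu_i/(X+v_i)$ have at most $D$ terms, with $u_i,v_i\in\bZ$, and suppose that $\Psi$ is nonzero in $\bF_p(X)$ for every $p\mid Q$. For $|c_j|\leq1$ put
$$
V(\xi)=\frac1H\sideset{}{^*}\sum_{1\leq j\leq H}c_j\,e\Big(\frac{\Psi(\xi+j)}{Q}\Big),
$$
where the star requires all denominators to be coprime to the modulus. Then
$$
|V(\xi)|^{2D}\leq U(\xi)+\sum_{p^3\mid Q}U_p(\xi),
$$
where $U$ and $U_p$ are nonnegative, have periods $Q$ and $p$ respectively, and satisfy
$$
\sum_{\xi\bmod Q}U(\xi)^2\ll_DQ^{\frac12},\qquad\sum_{\xi\bmod p}U_p(\xi)^2\ll_Dp^{\frac89}.
$$
\end{proposition}

\begin{proof}
The integer $Q$ has at most $D$ prime factors, each with exponent at most three. Put $k=2D$ and $n=H^k\geq Q^2$. For $\vj\in\{1,\dots,H\}^k$ let $\Phi_\vj(X)=\sum_{r}\Psi(X+j_r)$ and $c_\vj=\prod_rc_{j_r}$.

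Suppose that $\vj'$ is not a permutation of $\vj$, and let $p\mid Q$. We first show that $\Phi=\Phi_\vj-\Phi_{\vj'}$ has a simple pole modulo $p$. Write $\Phi=\sum_jn_j\Psi(X+j)$, where between one and $2k$ of the $n_j$ are nonzero modulo $p$. By Vandermonde's determinant, the least $l\geq0$ with $\sum_jn_jj^l\not\equiv0\pmod p$ satisfies $l<2k$. Let $\psi X^{-w}$, with $1\leq w\leq D$, be the leading term of $\Psi\bmod p$ at infinity. The coefficient of $X^{-w-l}$ in $\Phi$ is then $\psi\binom{-w}{l}\sum_jn_jj^l\not\equiv0$. So $\Phi$ is a nonzero sum of simple fractions, as required. In particular $\Phi'$ has $O(1)$ zeros modulo $p$.

Call a pair $(\xi\bmod p,\vj)$ \emph{admissible} if no $\xi+j_r+v_i$ is divisible by $p$. When $p^3\mid Q$, define its \emph{jet} to be $(\xi,\Phi_\vj'(\xi),\Phi_\vj''(\xi))\in\bF_p^3$. Call the pair \emph{heavy} if more than $np^{-5/3}$ admissible pairs have this jet, and \emph{light} otherwise. At most $p^{8/3}$ jets come from heavy pairs. Each function occurs at most $k!$ times among the $\Phi_\vj'$, so Lemma \ref{lem:jets} bounds the number of heavy pairs by $O(np^{8/9}+p^5)=O(np^{8/9})$. Let $U_p(\xi)\in[0,1]$ be the proportion of $\vj$ for which $(\xi,\vj)$ is heavy. This function has the required properties.

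Now let
$$
U(\xi)=\frac1n\Big|\sum_\vj c_\vj\,e\big(\Phi_\vj(\xi)/Q\big)\Big|,
$$
the sum being over those $\vj$ for which $(\xi,\vj)$ is admissible at each $p\mid Q$ and light at each $p$ with $p^3\mid Q$. Expanding $V^k$ gives the asserted inequality.

In $\sum_\xi U(\xi)^2$, the pairs $\vj,\vj'$ that are permutations of each other contribute $O(Q/n)=O(1)$. For any other pair the sum over $\xi$ factors into sums of $e(u\Phi(\xi)/p^i)$, where $p^i\,\|\,Q$ and $p\nmid u$, subject to conditions on $\xi\bmod p$ only. If $i=1$, this sum is $O(p^{1/2})$ by \eqref{eq:Weil}. If $i\geq2$, Taylor expansion shows that a class $\xi_0\bmod p$ contributes nothing unless $p\mid\Phi'(\xi_0)$, which leaves $O(1)$ classes. For $i=2$ each of them contributes at most $p$. For $i=3$ each contributes $p$ times a quadratic Gauss sum modulo $p$. This has absolute value $p^{3/2}$ if $p\nmid\Phi''(\xi_0)$, and at most $p^2$ otherwise.

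Say that $\vj,\vj'$ are \emph{tangent at $p$}, where $p^3\mid Q$, if $(\xi_0,\vj)$ and $(\xi_0,\vj')$ are light and have the same jet for some $\xi_0$. We have shown that the sum over $\xi$ is $O((QQ')^{1/2})$, where $Q'$ is the product of the primes of tangency. If $p$ is the largest of these, then $Q'^3<p^4$ by \eqref{eq:lacunary}, so $Q'^{1/2}<p^{2/3}$. On the other hand, at most $np\cdot np^{-5/3}=n^2p^{-2/3}$ pairs are tangent at $p$. Summing over the $O(1)$ choices of $p$, and adding the pairs with $Q'=1$, we obtain $\sum_\xi U(\xi)^2\ll Q^{1/2}$.
\end{proof}

\section{Analysis of Weyl linear forms}\label{sec:analysis}

We may assume that $\alpha>0$ and $N\leq2x$. We prove Theorems \ref{thm:main} and \ref{thm:explicit} for the more general sum
$$
\cW_h(I,N)=\sum_{n\in I,\ N\mid n}\rho_h(n),
$$
where $I$ is any subinterval of $[x,2x]$. This generality is used in Section \ref{sub:whole}.

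\subsection{Binary quadratic forms and lattices}\label{sub:forms}

Fix representatives $F=[A,B,C]$ of the finitely many $\SL_2(\bZ)$-classes of integral binary forms of discriminant $\Delta$, primitive or not, omitting the negative definite ones. To each $F$ attach the matrix
$$
S=\begin{pmatrix}-B&-2C\\2A&B\end{pmatrix},\qquad\text{so that}\quad S^2=\Delta,\quad\det(\vz,S\vz)=2F(\vz).
$$
The group of automorphs of $F$ acts on $\{F>0\}$. It is a finite group of rotations for $F$ if $\Delta<0$, and is generated by $-1$ and a hyperbolic element if $\Delta>0$. In both cases it has as fundamental domain a half-open angular sector $\Omega$, on whose closure $F(\vz)\asymp|\vz|^2$.

If $\vz\in\bZ^2$ has coprime coordinates, choose $\vz^*\in\bZ^2$ with $\det(\vz^*,\vz)=1$. Then $F(X\vz^*+Y\vz)=[u,r,v]$ with
$$
v=F(\vz),\qquad r=\det(\vz^*,S\vz).
$$
By Gauss's correspondence, as $F$ and $\vz\in\Omega$ vary we obtain exactly once each pair $(v,r\bmod 2v)$ with $v>0$ and $r^2\equiv\Delta\pmod{4v}$.

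Fix a root $\omega$ of $f$ modulo $N$ and put $r_0=2\alpha\omega+\beta$. Consider the roots $\nu\bmod n$ with $N\mid n$ and $\nu\equiv\omega\pmod N$. Under $v=\alpha n$, $r=2\alpha\nu+\beta$, they correspond to the pairs with $\alpha N\mid v$ and $r\equiv r_0\pmod{2\alpha N}$. The matrix $S_0=\frac12(S-r_0)$ is integral, and
$$
\det(\vz,S_0\vz)=v,\qquad\det(\vz^*,S_0\vz)=\tfrac12(r-r_0).
$$
The two congruences therefore say that $\vz$ lies in the lattice
$$
\Lambda=\{\vz\in\bZ^2:S_0\vz\equiv0\ (\mathrm{mod}\ \alpha N)\}.
$$
If $\bZ^2/\Lambda$ is not cyclic, then $\Lambda$ has no vector with coprime coordinates and can be ignored. Otherwise the Smith normal form of $S_0$ shows that $\bZ^2/\Lambda$ has order $q=\alpha N/\gcd(\alpha N,s_0)$, where $s_0\mid A$ is the greatest common divisor of the entries of $S_0$. Thus
$$
q\mid\alpha N,\qquad q\asymp N,\qquad S\Lambda\subset\Lambda.
$$
For nonzero $\vz\in\Lambda$, the number $2F(\vz)=\det(\vz,S\vz)$ is a nonzero multiple of $q$. Hence $|\vz|\gg\sqrt q$, and both vectors of a reduced basis of $\Lambda$ have length $\asymp\sqrt q$. For $l\mid q$ we put $\Lambda_l=\Lambda\cap l\bZ^2$. In a basis of $\bZ^2$ for which $\Lambda=\bZ\oplus q\bZ$, we have $\Lambda_l=l\bZ\oplus q\bZ$. So $\Lambda/\Lambda_l$ is cyclic of order $l$.

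We have written $\cW_h(I,N)$ as a sum of $O(N^\epsilon)$ expressions
\begin{equation}\label{eq:Sigma}
\Sigma=\sum_{\substack{\vz\in\Lambda\cap\Omega,\ F(\vz)\in\alpha I\\ \gcd(z_1,z_2)=1}}e\Big(h\,\frac{\det(\vz^*,S\vz)-\beta}{2F(\vz)}\Big).
\end{equation}

\subsection{Dissection into cones}\label{sub:cones}

Let $R,J\geq1$ be parameters with
$$
qR^2J^2=x.
$$
Order by argument the primitive vectors of $\Lambda$ in the disc of radius $C_0\sqrt qR$. Here $C_0$ is a constant so large that consecutive vectors make an angle of at most $\pi/2$. Two consecutive vectors $\vp,\vp'$, named so that $|\vp|\leq|\vp'|$, span a \emph{cone} $\fc$. They form a basis of $\Lambda$, since the triangle with vertices $0,\vp,\vp'$ contains no other lattice point. Their sum lies outside the disc. Hence
$$
|\vp'|\asymp\sqrt qR,\qquad|\vp|\asymp\sqrt qR/\lambda
$$
for a power of two $\lambda$, with $1\leq\lambda\ll R$, which we attach to $\fc$.

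The edges of the cones carry $O(R^2)$ terms of \eqref{eq:Sigma}. Every other term has $\vz=s\vp+t\vp'$ for a unique cone, with integers
$$
1\leq s\leq L,\quad 1\leq t\leq T,\qquad\text{where } T=\lceil C_1J\rceil,\quad L=\lambda T,
$$
and $C_1\geq1$ is a constant.

A suitable element of $\SL_2(\bZ)$ sends $\vp$ to $(a,0)$ and $\vp'$ to $(b,\iota d)$, where
$$
a,d\geq1,\qquad ad=q,\qquad0\leq b<d,\qquad\iota=\pm1.
$$
It sends $\vz$ to $(as+bt,\iota dt)$. So $\vz$ has coprime coordinates exactly when $\gcd(as+bt,dt)=1$. In that case the image of $\vz^*$ has second coordinate congruent to $-\overline{as+bt}$ modulo $dt$. Apply $\det(\,\cdot\,,S\vz)$ to the identity $\vp=\det(\vp,\vz)\vz^*+\det(\vz^*,\vp)\vz$, in which $\det(\vp,\vz)=\iota qt$. We find that the summand of \eqref{eq:Sigma} equals $K(as+bt;dt)e(h\varphi(s))$, where
$$
K(z;c)=\one_{\gcd(z,c)=1}\,e\Big(-\frac{\iota h\bar z}{c}\Big),\qquad
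\varphi(s)=\frac{\iota\det(\vp,S\vz)}{2qtF(\vz)}-\frac{\beta}{2F(\vz)}.
$$

The set $I(\fc,t)$ of real $s\in[1,L]$ with $\vz\in\Omega$ and $F(\vz)\in\alpha I$ is a union of $O(1)$ intervals. On it we have $F(\vz)\asymp|\vz|^2\asymp x$. Since $|\vp|\asymp\sqrt x/L$ and $qtL\ll x$, it follows that
\begin{equation}\label{eq:phi}
\varphi^{(j)}(s)\ll_j\frac1{qtL^{j+1}}\qquad(s\in I(\fc,t),\ j\geq0).
\end{equation}

A \emph{family} $\cC$ is the set of all cones with given $\lambda$, $a$ and $\iota$. There are $O(x^\epsilon)$ families, so
\begin{equation}\label{eq:dissection}
\Sigma\ll R^2+x^\epsilon\max_{\cC}\sum_{\fc\in\cC}\Big|\sum_{t\leq T}\Sigma(\fc,t)\Big|,\qquad
\Sigma(\fc,t)=\sum_{s\in I(\fc,t)}K(as+bt;dt)e(h\varphi(s)).
\end{equation}
The vector $\vp$ is primitive in $\Lambda_a$ and belongs to two cones. Therefore
\begin{equation}\label{eq:family-size}
|\cC|\ll1+\frac{R^2}{a\lambda^2}\ll\frac{R^2}{\lambda^2}.
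\end{equation}
From now on we fix a family and write $b=b(\fc)$.

\subsection{Congruences between cones}\label{sub:spacing}

\begin{lemma}\label{lem:spacing}
If $l\mid q$ and $\Theta$ is a nonnegative function on $\bZ/l\bZ$, then
$$
\sum_{\fc\in\cC}\Theta(b(\fc))\ll x^\epsilon\,\frac{R^2}{\lambda}\Big(\frac1{R^2}+\frac1l\Big)^{\frac12}\Big(\sum_{b\bmod l}\Theta(b)^2\Big)^{\frac12}.
$$
When $l=q$, the last sum may be restricted to $0\leq b<d$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of linear maps of determinant one that preserve both $\Lambda$ and $\Lambda_l$, and let $\|g\|$ denote the Euclidean operator norm. We first show that
\begin{equation}\label{eq:group-count}
\#\{g\in\Gamma:\|g\|\leq X\}\ll X^\epsilon(1+X^2/l)\qquad(X\geq1).
\end{equation}
In a reduced basis of $\Lambda$, the map $g$ has integer entries $O(X)$, and $S$ is one of $O(1)$ integer matrices. Put $g_\pm=\frac12(g\pm SgS^{-1})$. Then $g_+$ commutes with $S$, $g_-$ anticommutes with $S$, and $2\Delta g_\pm$ are integral. Both $g_++g_-$ and $g_+-g_-$ have determinant one, so the parallelogram law gives $\det g_++\det g_-=1$.

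The maps $g$ and $S$ act on the cyclic group $\Lambda/\Lambda_l$, where they commute. Hence $gS-Sg=2g_-S$ maps $\Lambda$ into $\Lambda_l$, and its determinant $-4\Delta\det g_-$ is a multiple of $l$. This leaves $O(1+X^2/l)$ possibilities for the pair $(\det g_+,\det g_-)$.

The integer matrices that commute with $S$ form a lattice of rank two, as do those that anticommute with $S$. A nonzero matrix of either kind is invertible, because its kernel is stable under $S$ and $S$ has no rational eigenvector. So on each lattice the determinant is a binary quadratic form of nonsquare discriminant. By the divisor bound in the associated quadratic field, such a form takes any given value $O(X^\epsilon)$ times on vectors of size $O(X)$. This proves \eqref{eq:group-count}.

Now let $\fc,\tilde\fc\in\cC$ satisfy $b(\fc)\equiv b(\tilde\fc)\pmod l$, and define $g$ by $g\vp=\tilde\vp$, $g\vp'=\tilde\vp'$. The vector $s\vp+t\vp'$ lies in $\Lambda_l$ if and only if $l$ divides $as+bt$ and $dt$. This condition is the same for both cones, so $g\in\Gamma$. From
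$$
\iota q\,g\vz=\det(\vz,\vp')\tilde\vp+\det(\vp,\vz)\tilde\vp'
$$
we get $1\leq\|g\|\ll R^2/\lambda$. For given $g$, the conditions $|\vp|,|g\vp|\ll\sqrt qR/\lambda$ confine the primitive vector $\vp$ to a symmetric convex set of area $O(qR^2\lambda^{-2}\|g\|^{-1})$. Summing over dyadic ranges $\|g\|\asymp X$, we see that the number of such pairs of cones is
$$
\ll x^\epsilon\max_{1\leq X\ll R^2/\lambda}\Big(1+\frac{X^2}{l}\Big)\Big(1+\frac{R^2}{\lambda^2X}\Big)\ll x^\epsilon\,\frac{R^4}{\lambda^2}\Big(\frac1{R^2}+\frac1l\Big).
$$
Cauchy's inequality completes the proof.
\end{proof}

\subsection{Cancellation beyond the square root}\label{sub:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \eqref{eq:hypothesis} with $\eta<1$, and put $\sigma=\eta/10$.

\emph{Choice of parameters.} Let $q'=q/\gcd(h,q)$. Choose $Y\geq yx^\sigma$ so as to minimize $Y^4q'_{>Y}$; the minimum is attained at $yx^\sigma$ or at a prime. Set
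$$
Q=q'_{>Y},\qquad J=Yx^\sigma,\qquad H=\lfloor x^\sigma\rfloor.
$$
For $p\mid Q$, minimality gives $p^4Q_{>p}\geq Y^4Q$. So $Q$ satisfies \eqref{eq:lacunary}. Comparing $Y$ with $yx^\sigma$, which exceeds $\alpha$, we also get $Y^2Q^{1/2}\leq x^{1-8\sigma}/N$. Hence
\begin{equation}\label{eq:R-large}
R^2=\frac{x}{qJ^2}\geq x^{4\sigma}Q^{\frac12}.
\end{equation}
We must show that the right side of \eqref{eq:dissection} is $O(R^2J^2x^{-\delta})$. The term $R^2$ is acceptable. By \eqref{eq:family-size}, so is any family with $a>x^\sigma$, which contributes $O(J^2R+J^2R^2/a)$. We may therefore assume that $a$ is coprime to $q_{>Y}$.

Write $t=t_0t_1$, where $t_0$ is the product of the primes that divide $t$ exactly once and do not divide $hq$. The sum of $t_1^{-2/3}$ over all possible $t_1$ is $O(x^\epsilon)$, by its Euler product. So only $O(Jx^{\epsilon-\sigma/6})$ integers $t\leq T$ have $t_1>x^{\sigma/2}$ or $t\leq Jx^{-\sigma/2}$. Each of them contributes $O(R^2J)$, and we discard them. Fix one of the remaining $t$, so that $t_1\leq x^{\sigma/2}$ and $t_0\geq x^\sigma$. Write $\bE$ for the operation $\lambda R^{-2}\sum_{\fc\in\cC}$, which has total mass $O(1)$. It suffices to prove that
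\begin{equation}\label{eq:goal}
\bE\,|\Sigma(\fc,t)|\ll Lx^{-\delta}.
\end{equation}

\emph{Differencing.} We have a factorization $dt=c\,q_{>Y}\,t_0$ into pairwise coprime factors, where $c\leq x^2$ has no prime factor above $Y$. Write $c$ as a product of the least possible number of integers not exceeding $Y$. Any two of them have product greater than $Y$, so there are at most $1+4/\sigma$. Adding factors equal to one, we obtain $c=r_1\cdots r_m$, where $m$ depends only on $\eta$, all $r_i\leq Y$, and at least $(1+1/\eta)/\sigma$ of the $r_i$ equal one.

Let $\xi\equiv\bar abt\pmod{Qt_0}$. By the Chinese remainder theorem, and Euler's theorem modulo $c$,
$$
K(as+bt;dt)=\one_{\gcd(as+bt,dt)=1}\;e\Big(\frac{P(s)}{c}\Big)\,\kappa(s+\xi),\qquad
\kappa(z)=\one_{\gcd(z,Qt_0)=1}\,e\Big(\frac{h_0\bar z}{Qt_0}\Big).
$$
Here $P\in\bZ[X]$, and $h_0$ is coprime to $Qt_0$ and independent of $b$. The identity
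$$
\one_{\gcd(z,dt)=1}=\sum_{l\mid dt}\frac{\mu(l)}{l}\sum_{n\bmod l}e\Big(\frac{nz}{l}\Big)
$$
shows that
$$
\Sigma(\fc,t)\ll x^\epsilon\Big|\sum_{s\in I'}\kappa(s+\xi)\,e\Big(\theta s+\frac{P(s)}{c}+h\varphi(s)\Big)\Big|
$$
for some real $\theta$ and some interval $I'\subset I(\fc,t)$.

Since $r_iH\leq J\leq L$, we may apply \eqref{eq:vdC}. The $m$-fold difference with steps $k_ir_i$ annihilates $\theta s$. It turns $P(s)$ into a multiple of $\prod_ik_ir_i$, hence of $c$. By \eqref{eq:phi} it turns $h\varphi(s)$ into $O(|h|\prod_i(k_ir_i/L))=O(1/x)$, because $k_i/L\leq x^{-\sigma}$. Let $\Psi_\vk(X)$ be the same difference of $h_0/X$. We obtain
\begin{equation}\label{eq:differenced}
\Big|\frac{\Sigma(\fc,t)}{L}\Big|^{2^m}\ll x^\epsilon\Big(\frac1H+\frac1{H^m}\sum_\vk Z_\vk(\xi)\Big),
\end{equation}
where, with a maximum over intervals,
$$
Z_\vk(\xi)=\max_{I'\subset[1,L]}\frac1L\Big|\sideset{}{^*}\sum_{s\in I'}e\Big(\frac{\Psi_\vk(s+\xi)}{Qt_0}\Big)\Big|.
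$$
The function $\Psi_\vk$ is a sum of $2^m$ simple fractions. Its expansion at infinity begins with $(-1)^mm!\,h_0c\,k_1\cdots k_mX^{-m-1}$. So it is nonzero, and has a simple pole, modulo every prime factor of $Qt_0$ that does not divide $m!\,k_1\cdots k_m$.

\emph{The case $Q=1$.} Here the modulus $t_0\leq L$ is squarefree. Completing the sum and using \eqref{eq:Weil} gives
$$
Z_\vk(\xi)\ll x^\epsilon t_0^{-\frac12}\gcd(t_0,k_1\cdots k_m)^{\frac12}.
$$
The average of this over $\vk$ is $O(x^{\epsilon-\sigma/2})$, and \eqref{eq:goal} follows from \eqref{eq:differenced}.

\emph{The case $Q>1$.} Since $t_0\mid\xi$, the factor of the summand belonging to the modulus $t_0$, including its coprimality conditions, does not depend on $b$. We regard it as a coefficient. Cutting $[1,L]$ into blocks of length $H$ gives
$$
Z_\vk(\xi)\ll\frac HL+\frac HL\sum_{0\leq n<L/H}|V_{\vk,n}(\xi+nH)|,
$$
where $H/L\leq x^{-\sigma}$. Each $V_{\vk,n}$ is independent of $b$ and is a sum as in Proposition \ref{prop:large-values}, with $\Psi=\overline{t_0}\Psi_\vk$ and $D$ depending only on $\eta$. As $\gcd(at,Q)=1$, the map $b\mapsto\xi+nH$ permutes the classes modulo each divisor of $Q$. We apply Lemma \ref{lem:spacing} to $U$ with $l=Q$, and to $U_p$ with $l=p$. This yields
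$$
\bE\,|V_{\vk,n}(\xi+nH)|^{2D}\ll x^\epsilon\Big(\frac1{R^2}+\frac1Q\Big)^{\frac12}Q^{\frac14}+x^\epsilon\sum_{p^3\mid Q}\Big(\frac1{R^2}+\frac1p\Big)^{\frac12}p^{\frac49}.
$$
By \eqref{eq:R-large} we have $Q^{1/4}/R\leq x^{-2\sigma}$, and $R^2\geq p$ whenever $p^3\mid Q$. All prime factors of $Q$ exceed $x^\sigma$, so the right side is $O(x^{\epsilon-\sigma/18})$. H\"older's inequality now gives $\bE\,Z_\vk(\xi)\ll x^{\epsilon-\sigma/(36D)}$. Inserting this in \eqref{eq:differenced} and using H\"older's inequality once more, we obtain \eqref{eq:goal}.
\end{proof}

\subsection{Explicit exponents}\label{sub:explicit}

Theorem \ref{thm:explicit} rests on two moment estimates, which are proved in Section \ref{sub:aux}.

\begin{lemma}\label{lem:second-moment}
Let $t\leq T$, let $\cB$ be a block of $t$ consecutive integers, and let $\Theta(b)$ be the maximum of $|\sum_{s\in I'}K(as+bt;dt)|$ over subintervals $I'$ of $\cB$. Then
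$$
\sum_{0\leq b<d}\Theta(b)^2\ll x^\epsilon qt\gcd(h,t).
$$
\end{lemma}

\begin{lemma}\label{lem:high-moment}
Let $N$ be squarefree, $k\geq2$ and $(LT)^k\geq q^{1/2}$. For a constant $C_2$ put
$$
\Theta(b)=\max_{|u|,|v|\leq C_2}\Big|\sum_{\substack{1\leq s\leq L,\ 1\leq t\leq T\\ s\leq uL+v\lambda t}}K(as+bt;dt)\Big|.
$$
Then
$$
\sum_{0\leq b<d}\Theta(b)^{2k}\ll x^\epsilon\big(q\gcd(h,q)\big)^{\frac12}(LT)^{2k}.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
(1) Take $R^2=q$ and $J=\sqrt x/q$. We may assume that $J\geq1$, since otherwise the trivial bound suffices. For each $t$, cover $[1,L]$ by $O(L/t)$ blocks of $t$ consecutive integers. By \eqref{eq:phi}, the variation of $h\varphi$ on an interval of $I(\fc,t)$ within one block is $O(|h|/(qL^2))=O(|h|q/x)=O(1)$. Partial summation, Lemma \ref{lem:spacing} with $l=q$, and Lemma \ref{lem:second-moment} give
$$
\sum_{\fc\in\cC}|\Sigma(\fc,t)|\ll x^\epsilon\,\frac Lt\cdot\frac{\sqrt q}{\lambda}\big(qt\gcd(h,t)\big)^{\frac12}\ll x^\epsilon qJ\Big(\frac{\gcd(h,t)}{t}\Big)^{\frac12}.
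$$
Summing over $t\leq T$ in \eqref{eq:dissection}, we get $\Sigma\ll x^\epsilon qJ^{3/2}=x^{3/4+\epsilon}q^{-1/2}$.

(2) Take $J=q^{1/(4k)}$ and $R^2=x/(qJ^2)$. The hypothesis on $x$ gives $R^2\ll q$, and the desired bound follows from
\begin{equation}\label{eq:target}
\Sigma\ll x^\epsilon R^{2-\frac1k}J^2\big(q\gcd(h,q)\big)^{\frac1{4k}}.
\end{equation}
If $R^2<q^{1/2}$, then \eqref{eq:Burgess} is weaker than the trivial bound. So we assume that $R^2\geq q^{1/2}$, whence $J^2\leq R$. Since $R^{1/k}\ll J^2$, errors of size $O(x^\epsilon R^2J)$ are acceptable in \eqref{eq:target}.

We make three simplifications in \eqref{eq:dissection}. First, the $O(1)$ cones whose interior meets the boundary of $\Omega$ contribute $O(LT)=O(RJ^2)$. We may thus keep only the cones with interior in $\Omega$. Secondly, $h\varphi(s)\ll1/(tL)$ by \eqref{eq:phi}, so deleting the factor $e(h\varphi(s))$ costs $O(R^2\log x)$.

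Thirdly, we straighten the condition $F(\vz)\in\alpha I$. Write $F(s\vp+t\vp')=A's^2+B'st+C't^2$. This form has discriminant $\Delta q^2$, and $A'\asymp qR^2/\lambda^2\asymp x/L^2$, $B'/A'\ll\lambda$. For $X\asymp x$ the inequality $F(\vz)\leq X$ reads
$$
\Big|s+\frac{B't}{2A'}\Big|\leq\Big(\frac X{A'}+\frac{\Delta q^2t^2}{4A'^2}\Big)^{\frac12}=\Big(\frac X{A'}\Big)^{\frac12}+O\Big(\frac{\lambda^3T}{R^4}\Big),
$$
and the error term is $O(1)$. Up to $O(T)$ points per cone, the region of summation is therefore a signed sum of four of the regions in Lemma \ref{lem:high-moment}. This costs $O(R^2J)$ in all.

It remains to bound $\sum_\fc\Theta(b(\fc))$, with $\Theta$ as in Lemma \ref{lem:high-moment}. By H\"older's inequality, \eqref{eq:family-size}, and Lemma \ref{lem:spacing} applied to $\Theta^k$ with $l=q$, this sum is
$$
\ll x^\epsilon\Big(\frac R\lambda\Big)^{2-\frac1k}\Big(\sum_{0\leq b<d}\Theta(b)^{2k}\Big)^{\frac1{2k}}
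\ll x^\epsilon\Big(\frac R\lambda\Big)^{2-\frac1k}\lambda J^2\big(q\gcd(h,q)\big)^{\frac1{4k}}.
$$
This proves \eqref{eq:target}.
\end{proof}

\subsection{The whole range of levels}\label{sub:whole}

As in \cite{DFI}, we reduce bilinear forms to linear ones. The following observation spares us the usual coprimality conditions. Suppose that $\varrho(n)>0$, $\varrho(\Pi)>0$ and $\gcd(\Pi,\alpha\Delta)=1$. Let $\bE_\nu$ be the average over the roots $\nu$ of $f$ modulo $n\Pi$. Modulo each $p\mid\Pi$ there are exactly two roots, and they lift uniquely to every power of $p$. So for $m\mid\Pi$ the class of $\nu$ is uniformly distributed among the roots modulo $mn$. Hence, for every integer $h$,
\begin{equation}\label{eq:random-root}
\rho_h(mn)=\varrho(mn)\,\bE_\nu\,e\Big(\frac{h\nu}{mn}\Big)\qquad(m\mid\Pi).
\end{equation}
In this subsection we assume, as we may, that $\eta<1/10$. The notation for cones is not used here.

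\begin{proof}[Proof of Theorem \ref{thm:whole}{\rm(1)}]
The levels $N\leq x^{3/5}$ are covered by Theorem \ref{thm:main}. Let $\cM$ be the set of $m$ coprime to $\alpha\Delta$ with $\varrho(m)>0$, and put
$$
W(N)=\sum_{m\in\cM,\ x<mN<2x}\rho_h(mN).
$$
Then $\cW_h(x,N)=\sum_{m_0}W(m_0N)$, where $m_0$ runs over the integers composed of primes dividing $\alpha\Delta$. The terms with $m_0>x^{\eta/2}$ contribute $O(x^{1-\eta/2+\epsilon})$ in total. So it is enough to save a power in $\sum_{Y<N\leq2Y}|W(N)|$ for $x^{3/5}\leq Y\leq x^{1-\eta/2}$. Put $M=2x/Y$.

Let $\Pi$ be the least common multiple of the $m\in\cM$ with $m\leq M$. When $\varrho(N)>0$, insert \eqref{eq:random-root} in $W(N)$ and apply Cauchy's inequality to the average over $\nu$. For $m_1,m_2\in\cM$ write
$$
g=\gcd(m_1,m_2),\qquad l=m_1m_2/g,\qquad h'=h(m_2-m_1)/g.
$$
Using \eqref{eq:random-root} again, together with $\varrho(m_1N)\varrho(m_2N)=\varrho(gN)\varrho(lN)$, we find that
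$$
\sum_{\substack{Y<N\leq2Y\\ \varrho(N)>0}}\frac{|W(N)|^2}{\varrho(N)}\leq\sum_{\substack{m_1,m_2\in\cM\\ m_1,m_2\leq M}}\ \sum_{\substack{Y<N\leq2Y\\ x<m_1N,\,m_2N<2x}}\rho_{h'}(lN)\prod_{p\mid g}(2-\one_{p\mid N}).
$$
There are $O(M+M^2x^{-1/20})$ pairs with $m_1=m_2$ or $g>x^{1/20}$, and each contributes $O(Yx^\epsilon)$.

For any other pair, expand the product. The inner sum becomes a combination, with coefficients of total size $O(x^\epsilon)$, of sums $\cW_{h'}(I,dl)$ with $d\mid g$, $I\subset[X,2X]$ and $X=lY$. Here $x^{3/5}\leq X\leq4x^{7/5}$ and $dl\leq M^2\leq4x^{4/5}$. Therefore
$$
\frac X{dl}\geq x^{\frac{11}{20}}\geq X^{\frac1{10}}(dl)^{\frac12},\qquad1\leq|h'|\leq X^{2/\eta}.
$$
Theorem \ref{thm:main} applies with $y=1$ and saves a power of $x$. The whole right side is thus $O(M^2Yx^{-\delta})$ for some $\delta=\delta(\eta)>0$. By Cauchy's inequality, $\sum_{Y<N\leq 2Y}|W(N)|\ll x^{1-\delta/2+\epsilon}$.
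\end{proof}

For the second part we extract a prime factor with Ramar\'e's weights. We then group tuples of primes by the sum of their reciprocals modulo $N$, a step related to Karatsuba's treatment of short Kloosterman sums \cite{Karatsuba}. Its effect is to make the frequency divisible by $N$.

\begin{proof}[Proof of Theorem \ref{thm:whole}{\rm(2)}]
We may assume that $\varrho(N)>0$. Put $M=x/N$ and $w(m)=\varrho(mN)/\varrho(N)$. The function $w$ is multiplicative and bounded on prime powers, and $w(p)\leq\varrho(p)$ for $p\nmid\alpha\Delta$. Any nonnegative multiplicative function $w_1$ that is bounded on prime powers satisfies \cite[Theorem 01]{HT}
$$
\sum_{m\leq X}w_1(m)\ll\frac X{\log X}\exp\Big(\sum_{p\leq X}\frac{w_1(p)}p\Big)\qquad(X\geq2).
$$
Also $\sum_{p\leq X}\varrho(p)/p=\log\log X+O(1)$. In particular $\sum_{m\leq X}w(m)\ll X$.

Let $C\geq30$ be a constant to be chosen. Let $\cP$ be the set of primes $p\nmid\alpha\Delta N$ with $\varrho(p)=2$ and $(\log x)^C<p\leq x^{\eta/10}$. By the last display, the terms of $\cW_h(x,N)=\sum_{M<m<2M}\rho_h(mN)$ in which $m$ has no factor in $\cP$ contribute $O(\varrho(N)M\log\log x/\log x)$.

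Write each other $m$ in all possible ways as $p\ell$ with $p\in\cP$, with the weight $(1+\#\{p'\in\cP:p'\mid\ell\})^{-1}$. Unless $m$ is divisible by the square of a prime in $\cP$, the weights add up to one and $\varrho(p\ell N)=2\varrho(\ell N)$. The exceptions cause an error $O(\varrho(N)M(\log x)^{-C})$. Apply \eqref{eq:random-root} with $n=\ell N$ and $\Pi=\prod_{p\in\cP}p$. Split $\cP$ into ranges $P<p\leq2P$ with $P\geq(\log x)^C$, and detect the interval $M/\ell<p<2M/\ell$ by additive characters. Each of these two steps costs a factor $\log x$. A range that contains fewer than $P^{9/10}$ primes of $\cP$ is negligible. For a range with $n_0\geq P^{9/10}$ primes it suffices to show that
\begin{equation}\label{eq:bilinear}
\sum_{\ell\leq X}w(\ell)\,\bE_\nu|B|\ll\frac{X}{(\log x)^3},\qquad X=\frac{2M}P,\quad B=\frac1{n_0}\sum_pc_p\,e\Big(\frac{h\nu}{p\ell N}\Big),
\end{equation}
for arbitrary $|c_p|\leq1$.

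Choose an integer $k$ with $x^3\leq P^k\leq x^4$. Then $k\leq\log x\leq P^{1/10}$. The implied constants in the rest of this proof do not depend on $k$. Expand $B^k$ and group the tuples $(p_1,\dots,p_k)$ by the class of $\sum_i\overline{p_i}$ modulo $N$. Apply Cauchy's inequality over the classes, weighted by their sizes. This bounds $|B|^{2k}$ by a weighted average, over pairs of tuples in the same class, of the terms
$$
\prod_ic_{p_i}\overline{c_{p_i'}}\cdot e\Big(\frac{h'\nu}{D\ell N}\Big),\qquad h'=hD\sum_{i\leq k}\Big(\frac1{p_i}-\frac1{p_i'}\Big).
$$
Here $D\leq x^9$ is the product of the distinct primes that occur, and $N\mid h'$. The pairs of tuples that are permutations of each other have total weight at most $Nk!/n_0^k\leq1/x$. For the other pairs $h'\neq0$, because $k<P$. By \eqref{eq:random-root},
$$
\sum_{\ell\leq X}\varrho(\ell N)\,\bE_\nu\,e\Big(\frac{h'\nu}{D\ell N}\Big)=\sum_{\ell\leq X}\rho_{h'}(D\ell N)\prod_{p\mid D}\frac{1+\one_{p\mid\ell}}2=\frac1{\tau(D)}\sum_{d\mid D}\ \sum_{j\leq X/d}\rho_{h'}(jdDN).
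$$
We bound the terms with $j\leq x^{\eta/2}$ trivially and split the rest dyadically. This gives Weyl linear forms of level $dDN$ over moduli between $x^{\eta/2}$ and $x^{11}$. The integer $dDN/\gcd(h',dDN)$ divides $dD$, so it has no prime factor above $y=x^{\eta/10}$. Theorem \ref{thm:main} therefore applies, with a parameter depending only on $\eta$.

Since $X\geq x^{9\eta/10}$, we conclude that $\sum_{\ell\leq X}w(\ell)\bE_\nu|B|^{2k}\ll Xx^{-\delta}$, where $\delta=\delta(\eta)>0$ is independent of $C$. By H\"older's inequality, the left side of \eqref{eq:bilinear} is $O(Xx^{-\delta/(2k)})=O(XP^{-\delta/8})$. Taking $C\geq24/\delta$ finishes the proof.
\end{proof}

\subsection{Proofs of auxiliary estimates}\label{sub:aux}

We return to the notation of Section \ref{sub:cones}.

\begin{proof}[Proof of Lemma \ref{lem:second-moment}]
We may assume that $\gcd(a,t)=1$, since otherwise every term vanishes. Detecting $I'$ by additive characters costs a factor $\log2t$. So it is enough to prove the bound, uniformly in real $\theta$, for
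$$
\Theta_\theta(b)=\sum_{s\in\cB}K(as+bt;dt)e(\theta s)=\sum_{n_0\bmod d}A(n_0)\,e\Big(\frac{n_0b}{d}\Big).
$$
Fourier inversion modulo $dt$ gives
$$
A(n_0)=\frac1{dt}\sum_{\substack{n\bmod dt\\ n\equiv n_0\ (\mathrm{mod}\ d)}}\Kl(-\iota h,-n;dt)\sum_{s\in\cB}e\Big(s\Big(\theta+\frac{an}{dt}\Big)\Big).
$$
The $t$ points $an/(dt)$ are equally spaced modulo one, so the absolute values of the sums over $s$ add up to $O(t\log2t)$. Moreover $\gcd(h,n,dt)\leq\gcd(n_0,d)\gcd(h,t)$. By \eqref{eq:Kloosterman},
$$
|A(n_0)|^2\ll x^\epsilon\,\frac td\gcd(n_0,d)\gcd(h,t).
$$
Parseval's identity now gives $\sum_b|\Theta_\theta(b)|^2=d\sum_{n_0}|A(n_0)|^2\ll x^\epsilon dt\gcd(h,t)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:high-moment}]
Let $\cB$ be the set of integer points in $[1,L]\times[1,T]$, and put $Z=(q\gcd(h,q))^{1/2}(LT)^k\geq q$. We first show that every $\cA\subset\cB$ satisfies
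\begin{equation}\label{eq:subset-moment}
\sum_{0\leq b<d}\Big|\sum_{(s,t)\in\cA}K(as+bt;dt)\Big|^{2k}\ll x^\epsilon Z|\cA|^k.
\end{equation}
Only points with $\gcd(as,t)=1$ contribute, and no two of these are proportional. For such a point choose integers with $ast^*-ts^*=1$, and let $G_{s,t}(X)=(t^*X+s^*)/(tX+as)$. If $\gcd(as+bt,d)=1$, then $\overline{as+bt}\equiv t^*-tG_{s,t}(b)\pmod{dt}$. In that case $K(as+bt;dt)$ equals $e(\iota hG_{s,t}(b)/d)$ times a unimodular factor independent of $b$. Otherwise it vanishes.

Expand the power in \eqref{eq:subset-moment}. The tuples in which every point is repeated contribute $O(q|\cA|^k)$. In any other tuple we may suppose that $(s_1,t_1)$ occurs only once, so that
$$
E=\prod_{i=2}^{2k}(s_1t_i-s_it_1)\neq0.
$$
Let $p\mid d$ and $p\nmid\alpha hE$. Then $p\,\|\,q$ and $p\nmid a$. The simple pole $(-as_1:t_1)$ of $G_{s_1,t_1}$ on the projective line over $\bF_p$ differs from the poles of the other $G_{s_i,t_i}$, so \eqref{eq:Weil} applies at $p$. At the remaining primes we use the trivial bound, noting that those dividing $\alpha$ make up a bounded part of $q$. The sum over $b$ is therefore
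$$
\ll x^\epsilon\big(q\gcd(h,q)\gcd(E,q)\big)^{\frac12}.
$$
For $l\mid q$, the points with $l\mid s_1t-st_1$ form a lattice of index $l$ that contains $(s_1,t_1)$. Hence $O(LT/l)$ points of $\cB$ satisfy $l\mid s_1t-st_1\neq0$. It follows that the sum of $\gcd(E,q)$ over the tuples in question is $O(x^\epsilon(LT)^{2k})$. By Cauchy's inequality the sum of $\gcd(E,q)^{1/2}$ is $O(x^\epsilon|\cA|^k(LT)^k)$. This proves \eqref{eq:subset-moment}.

We pass to the maximum by dyadic chaining. Let $\cA_i$ be the region of summation obtained by rounding $u$ and $v$ down to multiples of $2^{-i}$, and put $\cA_{-1}=\emptyset$. These sets increase with $i$. For $1\leq2^i\leq L$, the set $\cA_i\setminus\cA_{i-1}$ has $O(2^{-i}LT)$ elements, and there are $O(4^i)$ possibilities for it as $u$ and $v$ vary. After the last step only $O(T)$ points remain. By \eqref{eq:subset-moment} and Minkowski's inequality,
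$$
\Big(\sum_{0\leq b<d}\Theta(b)^{2k}\Big)^{\frac1{2k}}\ll Tq^{\frac1{2k}}+x^\epsilon\sum_{1\leq2^i\leq L}(4^iZ)^{\frac1{2k}}(2^{-i}LT)^{\frac12}\ll x^\epsilon Z^{\frac1{2k}}(LT)^{\frac12},
$$
because $k\geq2$. This is the required bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bombieri} E.~Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. \textbf{88} (1966), 71--105.

\bibitem{BD} R.~de la Bret\`eche and S.~Drappeau, \emph{Niveau de r\'epartition des polyn\^omes quadratiques et crible majorant pour les entiers friables}, J. Eur. Math. Soc. \textbf{22} (2020), 1577--1624.

\bibitem{Burgess} D.~A.~Burgess, \emph{On character sums and primitive roots}, Proc. London Math. Soc. (3) \textbf{12} (1962), 179--192.

\bibitem{By} V.~A.~Bykovskii, \emph{Spectral expansions of certain automorphic functions and their number-theoretic applications}, Zap. Nauchn. Sem. LOMI \textbf{134} (1984), 15--33.

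\bibitem{DFI} W.~Duke, J.~B.~Friedlander and H.~Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. (2) \textbf{141} (1995), 423--441.

\bibitem{ESZ} J.~S.~Ellenberg, J.~Solymosi and J.~Zahl, \emph{New bounds on curve tangencies and orthogonalities}, Discrete Anal. (2016), Paper No.~18.

\bibitem{GR} S.~W.~Graham and C.~J.~Ringrose, \emph{Lower bounds for least quadratic non-residues}, in Analytic Number Theory, Progr. Math. \textbf{85}, Birkh\"auser, 1990, 269--309.

\bibitem{GM} L.~Grimmelt and J.~Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, arXiv:2505.00493.

\bibitem{HT} R.~R.~Hall and G.~Tenenbaum, \emph{Divisors}, Cambridge Tracts in Math. \textbf{90}, Cambridge Univ. Press, 1988.

\bibitem{HB} D.~R.~Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

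\bibitem{Hejhal} D.~A.~Hejhal, \emph{Roots of quadratic congruences and eigenvalues of the non-Euclidean Laplacian}, Contemp. Math. \textbf{53} (1986), 277--339.

\bibitem{Hooley1} C.~Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta Math. \textbf{110} (1963), 97--114.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem{IM} H.~Iwaniec and C.~J.~Mozzochi, \emph{On the divisor and circle problems}, J. Number Theory \textbf{29} (1988), 60--93.

\bibitem{Karatsuba} A.~A.~Karatsuba, \emph{Analogues of Kloosterman sums}, Izv. Math. \textbf{59} (1995), 971--981.

\bibitem{Ngo} H.~T.~Ngo, \emph{On roots of quadratic congruences}, arXiv preprint, July 2021.

\bibitem{Toth} \'A.~T\'oth, \emph{Roots of quadratic congruences}, Internat. Math. Res. Notices (2000), no.~14, 719--739.

\end{thebibliography}

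\end{document}
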